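\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Cov}{\operatorname{Cov}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\title{Differentiability of the surface tension in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $\sigma$ be the surface tension of an integer-valued random surface on $\Z^d$, such as the solid-on-solid or the discrete Gaussian model, in any dimension and at any positive temperature. At a $k$-irrational slope, $\sigma$ is differentiable in at least $k$ directions, and in all directions if $k\geq d-1$.
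\end{abstract}
\maketitle

\section{Introduction}

We study the regularity of the surface tension of integer-valued random surfaces, in the framework of \cite{Sh}. Throughout, $d\geq 2$. A potential is a function $V\colon\Z\to[0,\infty)$ with the following properties:
\begin{enumerate}
\item $V$ is even and not constant;
\item for some $K_0$ and all $n$, we have $0\leq V(n+1)-2V(n)+V(n-1)\leq K_0$.
\end{enumerate}
The main examples are $V(n)=\beta|n|^p$ with $1\leq p\leq 2$ and any $\beta>0$. The case $p=1$ is the solid-on-solid model, and $p=2$ is the discrete Gaussian model.

For $v\in L^{-1}\Z^d$, let $\Omega_L(v)$ be the set of $\phi\colon\Z^d\to\Z$ such that $\phi(x+Lz)=\phi(x)+Lv\cdot z$ for all $x,z\in\Z^d$. Put
\[
\sigma_L(v)=-\frac1{L^d}\log\sum_{\substack{\phi\in\Omega_L(v)\\ \phi(0)=0}}
\exp\Big(-\sum_{x\in\Z^d/L\Z^d}\ \sum_{i=1}^dV\big(\phi(x+e_i)-\phi(x)\big)\Big).
\]
For $u\in\R^d$ write $u_L=\lfloor Lu\rfloor/L$. It is classical that $\sigma_L(u_L)$ converges to a finite convex function $\sigma(u)$, the surface tension (see \cite{Sh}, Chapters 4 and 6). The Legendre transform of $\sigma$ describes the equilibrium shape of a crystal. The subdifferential $\partial\sigma(u)$ corresponds to the flat piece of that shape with slope $u$, which may have any dimension up to $d$. Convexity makes $\sigma$ differentiable almost everywhere, but it says nothing about a given slope.

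We say that $\sigma$ is differentiable at $u$ in the direction $e$ if $t\mapsto\sigma(u+te)$ is differentiable at $0$. These directions form a linear space. The resonances of $u$ form the lattice
\[
\cR(u)=\{z\in\Z^d: z\cdot u\in\Z\},
\]
and $u$ is called $k$-irrational if $\cR(u)$ has rank $d-k$. The model for what one may hope comes from the calculus of variations, that is, from zero temperature.

\begin{theorem}[\cite{Mather} for $d=1$, \cite{Senn} in general]\label{zero}
The minimal average action of a $\Z^{d+1}$-periodic variational problem of Moser type is differentiable at $u$ in every direction orthogonal to $\cR(u)$.
\end{theorem}

Its proof rests on the order structure of minimizers: two of them which touch must coincide. Random surfaces touch and cross with positive probability, so one has to ask \textit{whether thermal fluctuations can lock a surface at an irrational slope}. Our main result is that they cannot, in any dimension.

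\begin{theorem}\label{main}
Let
\begin{itemize}
\item $V$ be a potential and $d\geq2$,
\item $u\in\R^d$ be a $k$-irrational slope.
\end{itemize}
Then $\sigma$ is differentiable at $u$ in every direction orthogonal to $\cR(u)$, hence in at least $k$ directions. If $k\geq d-1$, then $\sigma$ is differentiable at $u$.
\end{theorem}

\begin{remark}
Thus $\partial\sigma(u)$ is parallel to the span of $\cR(u)$, and it is a point unless $u$ has two independent resonances. The latter fact is due to the temperature. The ground state energy of the solid-on-solid model is $\sum|u_i|$, which has a corner along every coordinate hyperplane.
\end{remark}

\subsection{Earlier results, and open questions}

For real-valued surfaces with a uniformly convex potential, $\sigma$ is $C^1$ by \cite{FS}, and $C^2$ under a further smoothness assumption by \cite{AW}. This fails for integer heights, since at low temperature there is a corner at $u=0$ \cite{BEF}. Sheffield \cite{Sh} proved that $\sigma$ is strictly convex, that the gradient phase of an irrational slope is unique, and that for $d=2$ localized phases have integer slopes. Durand and Lammers \cite{DL} relate the differentiability of the surface tension to the BKT transition, for the planar height function dual to the XY model. For $d\geq3$ planarity is lost, and the rigidity of sloped surfaces is the subject of \cite{AGP}. We know of no published differentiability result for $d\geq 3$ which holds at a prescribed slope and at every temperature.

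Our strategy is borrowed from Massart \cite{Massart}, who obtained the analogue of Theorem \ref{zero} for time-periodic Lagrangians on the two-torus. There, a corner gives a function on the Aubry set which is H\"older of order two. By Ferry's lemma \cite{Ferry,FFR} its values form a null set, and this is played against irrationality.

Here a corner means that changing the phase of the surface by $\delta$ costs at least $\varepsilon\delta$ per unit area. The H\"older estimate is replaced by Theorem \ref{holder}, which says that this cost is superlinearly small in the displacement of each site. The phases form a monotone curve, of finite length at each site. As in Ferry's lemma, the costs therefore add up to nothing, except where the curve has gaps. Irrationality makes the gaps sparse enough to be avoided.

Theorem \ref{holder} may be read as a large deviation version of the influence inequalities of \cite{KKL,Tal,GG}, and like them it relies on hypercontractivity. An ancestor is the bound of the Ising surface tension by the squared magnetization \cite{BLP80}. Theorem \ref{main} says nothing about rational slopes, and we leave two questions open.

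\begin{problem}
For $k\leq d-2$, at which $k$-irrational slopes and at which temperatures is $\sigma$ differentiable in exactly $k$ directions?
\end{problem}

\begin{problem}
Does Theorem \ref{main} hold for Lipschitz surfaces, that is, when $V$ may take the value $+\infty$?
\end{problem}

\section{Gibbs measures and corners of $\sigma$}

\subsection{Gibbs measures}

We work on finite pieces of $\Z^d$, of a torus or of a cylinder. In the last two cases heights obey a twisted periodicity, as in $\Omega_L(v)$. The sites of a piece are either free or boundary sites. We are given a mass $m\in[0,1]$, integer boundary values $b$, and a real function $\psi$ called the source. The energy of a configuration equal to $b$ on the boundary is
\[
\sum V\big(\phi(x)-\phi(y)\big)+m\sum\big(\phi(x)-\psi(x)\big)^2 .
\]
The sums include all edges with a free endpoint and all free sites, and possibly some boundary edges and sites. We call $(b,\psi)$ the data, and write $F(b,\psi)$ for minus the logarithm of the partition function. Two data are \textit{neighbours} if $b\leq b'\leq b+1$ and $\psi\leq\psi'\leq\psi+1$. Conditioning on some heights amounts to enlarging the boundary. We shall use five facts.

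\smallskip\noindent(P1) The energy is submodular in $(\phi,b,\psi)$. By the four functions theorem \cite{KR}, $F$ is submodular, and the FKG inequality holds. If $\mu,\mu'$ are the Gibbs measures of ordered data, then $\mu\leq\mu'$ stochastically, and the ratio $\mu'/\mu$ of their marginals on any set of sites is nondecreasing.

\smallskip\noindent(P2) Let $p,p'$ be the laws of one height for neighbouring data. Adding $1$ to the data adds $1$ to $\phi$, so $p'/p$ and $p(\cdot-1)/p'$ are nondecreasing. In particular $p$ is log-concave, and the two means differ by a number in $[0,1]$. With $K=2dK_0+2$, we also have
\begin{equation}\label{curv}
p(n)^2\leq e^Kp(n-1)p(n+1).
\end{equation}
Indeed this holds when all other heights are fixed, and it survives summation by the Cauchy--Schwarz inequality. It follows that the increments of $\log(p'/p)$ lie in $[0,K]$.

\smallskip\noindent(P3) For neighbouring data, reveal the sites one at a time, using the same quantile in both systems. This gives a coupling with $\phi\leq\phi'\leq\phi+1$. Given what has been revealed in both systems, the rest of each one has its own conditional Gibbs law.

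\smallskip\noindent(P4) For real $b$, put $\hat F(b,\psi)=\int_0^1F(\lfloor b+s\rfloor,\psi+s)\,ds$. This function is continuous, submodular, and unchanged when a constant is added to all its variables. Hence it is convex (compare \cite{Murota}). Indeed, after mollification its Hessian has nonpositive off-diagonal entries and zero row sums. If $m=0$ and $b$ is integer, then $\hat F=F$.

\smallskip\noindent(P5) Let $\zeta$ be random heights on some free sites, and $F(\zeta)$ the free energy with these heights fixed. Then $F\leq\E F(\zeta)-\Ent(\zeta)$, with equality when $\zeta$ has the Gibbs law. Here $\Ent$ is the Shannon entropy. For an integer variable $X$ and any real $a$, we have $\Ent(X)\leq C+\log(1+\E|X-a|)$.

\subsection{Definition of $B_\Sigma$}

For a set $\Sigma$ of free sites, define the Bhattacharyya distance
\[
B_\Sigma(\mu,\mu')=-\log\sum_{\omega\in\Z^\Sigma}\sqrt{\mu(\omega)\mu'(\omega)} .
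\]
It bounds the cost of passing from one Gibbs measure to the other across $\Sigma$.

\begin{lemma}\label{swap}
Split a piece into a left part containing $\Sigma$ and a right part, so that every edge between the parts has an endpoint in $\Sigma$. Take two data, indexed by $0$ and $1$, with Gibbs measures $\mu^0,\mu^1$. Let $F^{ij}$ be the free energy with data $i$ on the left and $j$ on the right. Then
\[
F^{01}+F^{10}\leq F^{00}+F^{11}+2B_\Sigma(\mu^0,\mu^1).
\]
\end{lemma}

\begin{proof}
Fixing the heights $\omega$ on $\Sigma$ decouples the two parts, so $e^{-F^{ij}}=\sum_\omega l_i(\omega)r_j(\omega)$ for some positive functions $l_i,r_j$. Apply the Cauchy--Schwarz inequality to $\sum\sqrt{l_0r_0\,l_1r_1}=\sum\sqrt{l_0r_1}\sqrt{l_1r_0}$.
\end{proof}

Theorem \ref{main} will be deduced from the following estimate. Its constants depend neither on $\Sigma$ nor on the correlations between sites.

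\begin{theorem}\label{holder}
Let
\begin{itemize}
\item $\mu,\mu'$ be the Gibbs measures of neighbouring data,
\item $\Delta_x\in[0,1]$ be the difference of their mean heights at $x$.
\end{itemize}
Then for every $\kappa>0$ there are $C_\kappa,\gamma>0$, depending only on $\kappa$ and $K$, such that for every $\Sigma$,
\[
B_\Sigma(\mu,\mu')\leq\sum_{x\in\Sigma}\big(\kappa\Delta_x+C_\kappa\Delta_x^{1+\gamma}\big).
\]
\end{theorem}

\section{Proof of Theorem \ref{main} assuming Theorem \ref{holder}}

We may assume that $\sigma$ is not differentiable at $u$. The size $L$ tends to infinity along factorials. Thus $(u+\theta e)_L=u_L+\theta e$ for large $L$, whenever $\theta$ is rational and $e\in\Z^d$.

\subsection{Confining the surface}

For $m>0$, let $\mu_s$ be the Gibbs measure on $\Omega_L(u_L)$ with mass $m$, source $u_L\cdot x+s$ and no boundary. Translation by $x$ turns $\mu_s$ into $\mu_{s+u_L\cdot x}$. Let $L^dG_L(m)$ be its free energy, averaged over $s\in[0,1]$. The function $G_L$ is concave and nondecreasing, and $\sigma_L(u_L)-o(1)\leq G_L(m)\leq C$. Along a subsequence, $G_L$ converges on $(0,1]$ to a concave function $G\geq\sigma(u)$.

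\begin{proposition}\label{tight}
There is a constant $C$ such that $G(m)\leq\sigma(u)+Cm$ for all $m$.
\end{proposition}

\begin{proof}
Some partial derivative of $\sigma$ fails to exist at $u$, say the first. So there are $c\in\R$ and $\varepsilon>0$ with $\sigma(u+te_1)\geq\sigma(u)+ct+\varepsilon|t|$ for all $t$.

Consider the massless slab $0\leq x_1\leq w$, taken modulo $L$ in the other coordinates. Omit the edges lying in $\{x_1=0\}$. Let $L^{d-1}A_w(h,h')$ be the value of $\hat F$ for the boundary values $u_L\cdot x+h$ and $u_L\cdot x+h'$ on the two sides. Write $A_w(t)=A_w(0,t)$ for constant $t$. The constants below do not depend on $w$, and $L$ is large depending on $w$.

\textit{Step 1. We have $A_w(0)\leq w\sigma(u)+C_0$.} Under the measure which defines $\sigma_L(u_L)$, the gradients are translation invariant and $\E\phi(x)=u_L\cdot x$. Their first moments are bounded. Indeed, energy minus entropy is $O(L^d)$, the energy grows at least linearly in these moments, and the entropy at most logarithmically.

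Apply (P5) to the heights on $\{x_1\in w\Z\}$. They are determined by at most $L^d/w+L$ gradients, so their entropy is $O(L^d/w+L)$. By (P4) and Jensen's inequality, each of the $L/w$ slabs has expected free energy at least $L^{d-1}A_w(0)$. The claim follows.

\textit{Step 2. For all real $t$,}
\begin{equation}\label{lin}
A_w(t)\geq w\sigma(u)+ct+\tfrac\varepsilon2|t|-1 .
\end{equation}
For rational $t$, fix the heights on each hyperplane $x_1=iw$ at $\lfloor u_L\cdot x+it+s\rfloor$ and average over $s$. This gives $A_w(t)\geq w\sigma_L(u_L+te_1/w)$. The function $a(t)=A_w(t)-w\sigma(u)-ct$ is convex and locally bounded, hence locally Lipschitz, uniformly in $L$. So for large $L$ we have $a(t)\geq\varepsilon|t|-1$ on $[-t_0,t_0]$, where $t_0=2(C_0+1)/\varepsilon$. Since $-1\leq a(0)\leq C_0$, convexity gives \eqref{lin} outside this interval as well.

\textit{Step 3. Sorting.} The $L^{d-1}$ translates of $(h,h')$ all give the same value of $A_w$. Replacing two of them by their minimum and their maximum does not increase the sum of the values. Finitely many such replacements sort the family, and the sorted pairs are constant. Thus, if $t_i$ and $t_i'$ list the values of $h$ and $h'$ in increasing order,
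\begin{equation}\label{sort}
A_w(h,h')\geq L^{1-d}\sum_iA_w(t_i'-t_i).
\end{equation}

\textit{Step 4. Fluctuations in a slab.} Put the boundary values $\lfloor u_L\cdot x+s\rfloor$ on both sides, and let $X_s(x)=\phi(x)-u_L\cdot x-s$. For $0<j<w$, let $Y_s$ be the average of $\E|X_s(x)|$ over the hyperplane $x_1=j$. Apply (P5) to this hyperplane, then \eqref{sort} and \eqref{lin} to the two slabs which it bounds. The terms $ct$ cancel up to a constant, so the free energy per unit area is at least
\[
w\sigma(u)+\varepsilon Y_s-C-\log(1+Y_s).
\]
Its average over $s$ is $A_w(0)$. By Step 1, $\int_0^1Y_s\,ds\leq C$.

The integral $\int_0^1\E|X_s(x)|\,ds$ is the same at all points of the hyperplane. By (P3), the integrand varies by at most $2$ over a period. Hence $\E|X_s(x)|\leq C$ for all $s$ and $x$. Since the law of $\phi(x)$ is log-concave, $\E X_s(x)^2\leq C$ too.

Finally, on the torus, fix the heights on $\{x_1\in w\Z\}$ at $\lfloor u_L\cdot x+s\rfloor$. Jensen's inequality gives $G_L(m)\leq A_w(0)/w+Cm$. Let $L$, and then $w$, tend to infinity.
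\end{proof}

By concavity, $(G(m)-\sigma(u))/m$ has a finite limit as $m\to0$. Therefore
\begin{equation}\label{om}
2G(m)-G(2m)-\sigma(u)=o(m).
\end{equation}
Also $\int_0^1\E_s(\phi(0)-s)^2ds=G_L'(m)\leq\frac2m\big(G_L(m)-G_L(m/2)\big)$. Using (P3) we get, for each $m$ and all large $L$,
\begin{equation}\label{mom}
\E_s\big(\phi(x)-u_L\cdot x-s\big)^2\leq C\quad\text{for all $s$ and $x$},
\end{equation}
with $C$ independent of $m$.

\subsection{Gaps}

Put $g(t)=\E_t\phi(0)$, so that $\E_t\phi(x)=g(t+u_L\cdot x)$. The function $g$ is nondecreasing and $g(t+1)=g(t)+1$. Hence the increments of $g$ over intervals which are disjoint modulo $1$ add up to at most $1$. Differentiating in $t$ and integrating over a period, we find
\begin{equation}\label{susc}
\sum_{y\in\Z^d/L\Z^d}\int_0^1\Cov_t\big(\phi(0),\phi(y)\big)\,dt=\frac1{2m}.
\end{equation}
All the terms are nonnegative.

The next lemma is needed only for the last assertion of Theorem \ref{main}. Its proof adapts the bounded energy argument of \cite{BLP79}.

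\begin{lemma}\label{rankone}
Assume that $\cR(u)$ has rank one, and let $\eta>0$. There is a rational $\delta\in(0,1]$ such that, for all small $m$ and then all large $L$, we have $g(t+\delta)-g(t)\leq\eta$ for all $t$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $t\in[0,1]$, $\delta\to0$, $m\to0$ and $L\to\infty$, for which \eqref{mom} holds. Couple $\mu_t$ and $\mu_{t+\delta}$ by (P3) and take a local limit. We get a pair $\phi\leq\phi'\leq\phi+1$ whose laws are massless Gibbs measures on $\Z^d$. The function $\Delta(x)=\E(\phi'(x)-\phi(x))$ satisfies $\Delta(0)\geq\eta$.

If the $x_i$ are distinct modulo $\cR(u)$, then the intervals $t+u_L\cdot x_i+[0,\delta]$ are eventually disjoint modulo $1$. So $\sum\Delta(x_i)\leq1$. A class modulo $\cR(u)$ has at most $2n+1$ points with $|x|_\infty\leq n$, whence $\sum_{|x|_\infty\leq n}\Delta(x)\leq2n+1$. Let $N_n$ be the number of sites with $|x|_\infty=n$ and $\phi(x)\neq\phi'(x)$. By Fatou's lemma, $N=\liminf N_n$ is almost surely finite.

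Consider the Gibbs measures in $\{|x|_\infty<n\}$ with boundary values $\phi$ and $\phi'$. Their ratio depends on at most $2dN_n$ heights. By Theorem \ref{holder}, their Bhattacharyya distance is at most $CN_n$. Almost surely they converge locally to extremal Gibbs measures $\nu_\phi$ and $\nu_{\phi'}$, whose averages are the laws of $\phi$ and $\phi'$. Distinct extremal Gibbs measures are mutually singular (for these facts see \cite{Georgii}, Chapter 7). But $B_\Sigma(\nu_\phi,\nu_{\phi'})\leq CN$ for every finite $\Sigma$, so $\nu_\phi=\nu_{\phi'}$. Hence $\phi$ and $\phi'$ have the same law, which contradicts $\Delta(0)\geq\eta$.
\end{proof}

\subsection{The cost of one step}

The space $\cR(u)^\perp$ is spanned by integer vectors. So if Theorem \ref{main} fails, there are a primitive $e\in\Z^d$ and $\varepsilon>0$ such that
\begin{equation}\label{corner}
\sigma(u+\theta e)+\sigma(u-\theta e)-2\sigma(u)\geq\varepsilon\theta\quad\text{for all }\theta>0,
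\end{equation}
and either $e\perp\cR(u)$ or $\cR(u)$ has rank one. Put $r=|e|_\infty$. We choose constants in the following order:
\begin{itemize}
\item $\kappa=\varepsilon/(60r)$, with $C_\kappa,\gamma$ given by Theorem \ref{holder};
\item $\eta=1/N$, with $N$ an integer such that $C_\kappa(2\eta)^\gamma\leq\kappa$;
\item an integer $R$ with $(\kappa+C_\kappa)Nd/R\leq\kappa$;
\item a rational $\delta\in(0,1]$. If $e\perp\cR(u)$, we require $\operatorname{dist}(z\cdot u,\Z)>\delta$ for all $z\in\Z^d$ with $|z|_\infty<R$ and $z\cdot e\neq0$. Otherwise $\delta$ is given by Lemma \ref{rankone};
\item $A\geq1$ with $8C_\kappa N^3r^2/A\leq\kappa\delta$.
\end{itemize}
Then $m$ is taken small, and finally $L$ large.

We work on the cylinder $\Z^d/\{z\in L\Z^d:z\cdot e=0\}$, which covers the torus. The level of $x$ is $e\cdot x$, and each level has $L^{d-1}$ sites. The layer $\Lambda_j$ consists of the levels in $[j,j+r)$. No edge jumps over a layer. The \textit{cell} between $\Lambda_i$ and $\Lambda_j$ has these two layers as its boundary. Its energy includes the sites with level in $[i+r,j+r)$, and the edges whose higher endpoint has such a level. The energies of consecutive cells then add up.

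Let $W$ be a large integer, and consider the cell between $\Lambda_0$ and $\Lambda_{2W}$. For $t\in\R$, couple $\mu_t$ and $\mu_{t+\delta}$ by (P3), revealing $\Lambda_0$ first and $\Lambda_{2W}$ next. Call $(\xi^0,\zeta^0)$ and $(\xi^1,\zeta^1)$ the heights of the two systems on these layers. Let $F^{ij}$ be the free energy of the cell with boundary values $(\xi^i,\zeta^j)$, and with source $u_L\cdot x+t+i\delta$ below level $W$ and $u_L\cdot x+t+j\delta$ from level $W$ on.

\begin{lemma}\label{step}
There is an integer $W\in[A/m,4A/m]$ such that
\[
\int_0^1\E\big(F^{01}+F^{10}-F^{00}-F^{11}\big)\,dt\leq15r\kappa\delta L^{d-1}.
\]
\end{lemma}

\begin{proof}
Let $T$ be the set of sites with level in $[W,W+2Nr)$. It is a union of $2N$ layers.

\textit{Choice of $W$.} Let $M_x$ be the conditional expectation of $\phi(x)$ under $\mu_t$, given the two boundary layers, and let $v_t(x)$ be its variance. Raising one boundary height by $1$ raises $M_x$ by at most $1$. So $\sum_y\phi(y)-M_x$ is nondecreasing, where $y$ runs over the two layers. By the FKG inequality,
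\[
v_t(x)=\Cov_t(\phi(x),M_x)\leq\sum_y\Cov_t(\phi(x),\phi(y)).
\]
Sum over $x\in T$ and integrate over $t$. Then average over the integers $W\in[W_0,2W_0)$, where $W_0=\lceil A/m\rceil$. By \eqref{susc}, some $W$ satisfies
\begin{equation}\label{var}
\sum_{x\in T}\int_0^1v_t(x)\,dt\leq\frac{2Nr^2}{A}L^{d-1}.
\end{equation}

\textit{Choice of the cut.} Put $\Delta_t(x)=\E_{t+\delta}\phi(x)-\E_t\phi(x)$, so that $\int_0^1\Delta_t(x)\,dt=\delta$. Call $x$ bad if $\Delta_t(x)>\eta$. Let $\Gamma$ be the grid of sites having some coordinate divisible by $R$. Translate it so that $|\Gamma\cap T|\leq(d/R)|T|$. Its complement is a union of cubes.

In each cube, fewer than $N$ levels contain a bad site. Indeed, if $e\perp\cR(u)$, then sites of one cube with distinct levels give intervals $t+u_L\cdot x+[0,\delta]$ which are disjoint modulo $1$. In the other case there is no bad site at all.

So in each cube at least $N$ of the layers of $T$ have no bad site. Among them choose the one on which $\sum\Delta_t(x)$, taken within the cube, is least. Let $\Sigma_1$ be the union of the chosen pieces of layers, and put $\Sigma=\Sigma_1\cup(\Gamma\cap T)$. A path which crosses $T$ and avoids $\Gamma$ stays in one cube, so it meets $\Sigma_1$. Thus $\Sigma$ separates the two boundary layers. Moreover
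\[
\int_0^1\sum_{\Sigma_1}\Delta_t\,dt\leq2r\delta L^{d-1},\qquad
\int_0^1\sum_{\Gamma\cap T}\Delta_t\,dt\leq\frac{2Ndr}R\,\delta L^{d-1}.
\]

\textit{The cost of the cut.} The data defining $F^{00}$ and $F^{11}$ are neighbours. Let $D_x\in[0,1]$ be the difference of their mean heights, a random variable with mean $\Delta_t(x)$. If $x$ is not bad, Chebyshev's inequality gives
\[
\E D_x^{1+\gamma}\leq(2\eta)^\gamma\Delta_t(x)+2N^2\big(v_t(x)+v_{t+\delta}(x)\big).
\]
On $\Gamma\cap T$ we use $D_x^{1+\gamma}\leq D_x$. By Theorem \ref{holder}, \eqref{var} and the choice of the constants,
\[
\int_0^1\E B_\Sigma\,dt\leq(4r+2r+1)\kappa\delta L^{d-1}\leq7r\kappa\delta L^{d-1}.
\]

Apply Lemma \ref{swap}, taking as left part $\Sigma$ together with the sites joined to $\Lambda_0$ outside $\Sigma$. There the mixed sources change at $\Sigma$ rather than at level $W$. They differ from ours by $\pm\delta$ on a subset of $T$, with opposite signs in the two mixed systems. The mean heights of these two systems differ by at most $1$. By Jensen's inequality, correcting the sources therefore adds at most $2m\delta|T|$ to $F^{01}+F^{10}$. This is less than $r\kappa\delta L^{d-1}$ for small $m$.
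\end{proof}

\subsection{Staircases}

Passing to a subsequence, we may assume that $W$ does not depend on $L$. Put
\[
w=2W,\qquad\theta=\delta/w\geq\delta m/(8A),\qquad a(j)=\delta\lfloor(j+W)/w\rfloor .
\]
For a function $\alpha\colon\Z\to\R$, consider the cell between $\Lambda_0$ and $\Lambda_L$, with source $\psi=u_L\cdot x+\alpha(e\cdot x)+s$ and boundary values $\lfloor\psi\rfloor$. Let $L^d\cG(\alpha,m)$ be its free energy, averaged over $s\in[0,1]$. Then $\cG$ is concave in $m$, and convex in $\alpha$ by (P4).

For $\alpha=0$ and $\alpha=\pm a$, the configurations extend to elements of $\Omega_L(u_L)$ and $\Omega_L(u_L\pm\theta e)$ respectively. So $\cG(0,2m)\geq G_L(2m)$ and $\cG(\pm a,0)\geq\sigma_L(u_L\pm\theta e)$. Using concavity between the masses $0$ and $2m$, then convexity in $\alpha$ and \eqref{corner}, we get
\begin{equation}\label{lower}
\cG(a,m)+\cG(-a,m)\geq\sigma(u)+\tfrac\varepsilon2\theta+G(2m)-o(1)
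\end{equation}
as $L\to\infty$.

For the opposite bound, define
\[
f^{ij}=\int_0^1\big(\E F^{ij}-\Ent(\zeta^j\mid\xi^i)\big)\,dt .
\]
By periodicity in $t$, we have $f^{00}=f^{11}$, and the $f^{ij}$ do not change when the cell is translated. By (P3), the law of $\zeta^j$ given $(\xi^0,\xi^1)$ depends only on $\xi^j$. Hence $\Ent(\zeta^j\mid\xi^i)\geq\Ent(\zeta^j\mid\xi^j)$, and Lemma \ref{step} yields
\[
f^{01}+f^{10}\leq2f^{00}+15r\kappa\delta L^{d-1}.
\]

Cut the torus into $M=L/w$ cells. The number $f^{00}$ is the mean energy of a cell minus its entropy given its left layer, averaged over the phase. The total entropy is at most the sum of these conditional entropies plus the entropy of $\Lambda_0$. By \eqref{mom},
\[
Mf^{00}\leq L^dG_L(m)+O(L^{d-1}).
\]
Here and below, the implied constants may depend on $m$.

Now apply (P5) to the system defining $\cG(a,m)$, with the following Markov chain on the layers $\Lambda_w,\dots,\Lambda_{(M-1)w}$. The heights on $\Lambda_{iw}$ have their law under $\mu_{s+i\delta}$. The pair of layers $\Lambda_{iw},\Lambda_{(i+1)w}$ has the law of $(\xi^0,\zeta^1)$ for that cell, with $t=s+i\delta$. After averaging over $s$, each inner cell contributes $f^{01}$. The two end cells contribute at most $O(L^{d-1})$, as one sees by filling them with $\lfloor\psi\rfloor$ and using \eqref{mom}. So
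\[
L^d\cG(a,m)\leq(M-2)f^{01}+O(L^{d-1}).
\]
The pairs $(\xi^1,\zeta^0)$ give the same bound for $-a$, with $f^{10}$. Altogether,
\[
\cG(a,m)+\cG(-a,m)\leq2G(m)+15r\kappa\theta+o(1).
\]
Compare with \eqref{lower}, and recall that $15r\kappa=\varepsilon/4$. We obtain
\[
\frac{\varepsilon\delta}{32A}\,m\leq\frac\varepsilon4\theta\leq2G(m)-G(2m)-\sigma(u)
\]
for all small $m$. Since $\delta$ and $A$ do not depend on $m$, this contradicts \eqref{om}. Theorem \ref{main} is proved. \qed

\section{Proof of Theorem \ref{holder}}

We first treat one site. For a law $q$ on $\Z$, let $Q(q,\cdot)$ be the nondecreasing map which sends the standard Gaussian law to $q$. It is also nondecreasing in $q$, for the stochastic order. Write $I(q|p)$ for the relative entropy. Let $p,p'$ be as in (P2), and put
\[
\ell=\log(p'/p),\qquad p_t\propto pe^{t\ell}\quad(0\leq t\leq1),\qquad J=I(p|p')+I(p'|p).
\]
Let $\Delta$ be the difference of the means of $p'$ and $p$. Each $p_t$ satisfies \eqref{curv}. Since $\log\sum pe^{t\ell}$ vanishes at $t=0$ and $t=1$,
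\begin{equation}\label{drift}
\int_0^1\E_{p_t}\ell\,dt=0 .
\end{equation}

\begin{lemma}\label{onesite}
\begin{enumerate}
\item We have $J\leq K\Delta$. For every $\kappa>0$ there is $c_0>0$, depending only on $\kappa$ and $K$, such that $J\leq\kappa\Delta$ whenever $\Delta\leq c_0$.
\item If $Z,\tilde Z$ are standard Gaussian variables with correlation $\rho\in(0,1)$, then
\[
\int_0^1\E\big|\ell(Q(p_t,Z))-\ell(Q(p_t,\tilde Z))\big|\,dt\leq C\Delta\arccos\rho,
\]
where $C$ depends only on $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Observe first that if $q$ satisfies \eqref{curv}, then
\begin{equation}\label{tail}
q[l-n,l)\geq\tfrac16\quad\Longrightarrow\quad q(l)\geq e^{-Cn^2}.
\end{equation}
Indeed, some $i\in[l-n,l)$ has $q(i)\geq1/(6n)$, hence $q(i)/q(i-1)\geq1/(6n)$. Each further ratio is at least $e^{-K}$ times the previous one.

Put $a_l=\ell(l)-\ell(l-1)\in[0,K]$ and $s_l=p'[l,\infty)-p[l,\infty)\geq0$.

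(1) We have $J=\sum a_ls_l$ and $\Delta=\sum s_l$, so $J\leq K\Delta$. It is enough to show that the indices with $a_l>\kappa/2$ contribute $o(\Delta)$ to $\sum s_l$ as $\Delta\to0$. Let $l_0$ be a median of $p$. For small $\Delta$, both laws give mass at least $1/3$ to $(-\infty,l_0]$ and to $[l_0,\infty)$. By reflection, exchanging $p$ and $p'$, we need only treat the indices $l>l_0$.

Let $l_0+n$ be the first of them with $a_l>\kappa/2$, and put $\alpha=p'[l_0+n,\infty)$. For $l_0<l\leq l_0+n$,
\[
s_l=\sum_{i\geq l>j}\big(p'(i)p(j)-p(i)p'(j)\big)\geq\kappa'\alpha,\qquad\kappa'=\tfrac13(1-e^{-\kappa/2}).
\]
To see this, note that all terms are nonnegative, and keep those with $i\geq l_0+n$ and $j\leq l_0$. Hence $\Delta\geq\kappa'n\alpha$. So $\alpha\to0$, and $n\to\infty$ by \eqref{tail}.

The sequence $p'[l,\infty)$ is log-concave. Its successive ratios beyond $l_0+n$ are therefore at most $(3\alpha)^{1/n}$. Thus
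\[
\sum_{l\geq l_0+n}s_l\leq\frac{\alpha}{1-(3\alpha)^{1/n}}\leq\frac\Delta{\kappa'}\Big(\frac1n+\frac1{|\log3\alpha|}\Big)=o(\Delta).
\]

(2) Fix $t$ and $l$, and let $X$ have law $p_t$. Let $\alpha$ be the smaller of the probabilities of $X\geq l$ and $X<l$, and let $z\geq0$ be the Gaussian quantile with tail $\alpha$. The probability that exactly one of $Q(p_t,Z)$ and $Q(p_t,\tilde Z)$ is $\geq l$ equals
\[
\frac1\pi\int_\rho^1\frac{e^{-z^2/(1+\tau)}}{\sqrt{1-\tau^2}}\,d\tau\leq e^{-z^2/2}\arccos\rho\leq C\alpha\sqrt{|\log\alpha|}\,\arccos\rho .
\]
By symmetry, suppose that $\alpha$ is the probability of $X\geq l$. Put $D=\E(l-X\mid X<l)\geq1$. Then $\Cov(1_{X\geq l},X)\geq\alpha D/2$. Markov's inequality gives $p_t[l-2D,l)\geq1/4$, so $|\log\alpha|\leq CD^2$ by \eqref{tail}. The probability above is thus at most $C\Cov(1_{X\geq l},X)\arccos\rho$. Multiply by $a_l$, sum over $l$, and use $\Delta=\int_0^1\Cov_{p_t}(\ell(X),X)\,dt$.
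\end{proof}

Write $\vee$ and $\wedge$ for the maximum and the minimum in the stochastic order.

\begin{lemma}\label{entropy}
Let $p^0,p^1$ satisfy \eqref{curv}, with $p^1/p^0$ nondecreasing. Assume that $p^0$, $p^1$ and $q$ have finite second moments. Then
\[
I(q\vee p^1|p^1)\leq I(q|p^0)\qquad\text{and}\qquad I(q\wedge p^0|p^0)\leq I(q|p^1).
\]
\end{lemma}

\begin{proof}
Put $q^+=q\vee p^1$ and $q^-=q\wedge p^1$. Pointwise, $q^++q^-=q+p^1$ and $|q^+-q^-|\leq|q-p^1|$. By convexity,
\[
\textstyle\sum q^+\log q^++\sum q^-\log q^-\leq\sum q\log q+\sum p^1\log p^1 .
\]
Since $\log(p^1/p^0)$ is nondecreasing and $q^+\geq p^1$ stochastically,
\[
\textstyle\sum q^+\log p^1+\sum q^-\log p^0\geq\sum q\log p^0+\sum p^1\log p^1 .
\]
Subtracting, we get $I(q^+|p^1)+I(q^-|p^0)\leq I(q|p^0)$. The second inequality follows by reflection.
\end{proof}

We now enumerate $\Sigma=\{x_1,\dots,x_n\}$. A history $\omega$ is a list of heights at the first few sites. Let $p^\omega,p'^\omega$ be the conditional laws of the next height under $\mu,\mu'$, with the associated $\ell^\omega,p_t^\omega,J^\omega$. Let $D_j(\omega)\in[0,1]$ be the difference of the conditional means at a later site $x_j$. Put $f(\omega)=\log(\mu'(\omega)/\mu(\omega))$. Then $f$ is nondecreasing, and $f(\omega i)=f(\omega)+\ell^\omega(i)$, where $\omega i$ is $\omega$ followed by $i$.

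Call a law $q$ \textit{admissible} at $\omega$ if $p^\omega\leq q\leq p'^\omega$ stochastically. Conditional means are nondecreasing in the history. So for admissible $q$, and $x_j$ beyond the next site,
\begin{equation}\label{super}
\sum_iq(i)D_j(\omega i)\leq D_j(\omega).
\end{equation}
The \textit{cost} of $q$ is
\[
c^\omega(q)=\tfrac12\big(I(q|p^\omega)+I(q|p'^\omega)\big).
\]
Each $p_t^\omega$ is admissible. It costs at most $J^\omega/2$, since $I(p_t|p)$ increases and $I(p_t|p')$ decreases with $t$.

Suppose that the heights are drawn one after the other from admissible laws $q_1,\dots,q_n$, which may depend on the past and on extra randomness. Let $P$ be their joint law. By Jensen's inequality, then the chain rule and the convexity of relative entropy,
\begin{equation}\label{control}
B_\Sigma(\mu,\mu')\leq\tfrac12\big(I(P|\mu)+I(P|\mu')\big)\leq\E\sum_{j=1}^nc^{\omega_{<j}}(q_j).
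\end{equation}

We have to find a cheap way of drawing. The difficulty is that $D_j$ may become large after a rare history. The idea is to follow a noisy copy of a reference sequence. The noise makes it unlikely that $D_j$ is large for both sequences, while monotonicity allows us to steer away from the large values which the reference does not have.

Fix $\kappa$, and take $c_0$ from Lemma \ref{onesite}(1). Choose $\rho<1$ so that $C\arccos\rho\leq\kappa$ in Lemma \ref{onesite}(2). Let $t_j$ be uniform on $[0,1]$ and let $(Z_j,\tilde Z_j)$ be a standard Gaussian pair with correlation $\rho$, all these being independent. Define the reference sequence by
\[
\tilde\omega_j=Q\big(p_{t_j}^{\tilde\omega_{<j}},\tilde Z_j\big).
\]
Call step $j$ \textit{marked} if $D_j(\tilde\omega_{<j})>c_0$.

A player builds a second sequence $\omega$. At step $j$ she knows the past of both sequences and $t_j$. She chooses an admissible $q_j$, and then $\omega_j=Q(q_j,Z_j)$. At a marked step she must choose $p_{t_j}^{\omega_{<j}}$, and pays nothing. At any other step she chooses freely and pays the cost. For two histories of equal length, let $\Phi(\omega,\tilde\omega)$ be the infimum of her expected future payments.

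\begin{lemma}\label{lip}
If $\omega^0\leq\omega^1$, then
\[
|\Phi(\omega^1,\tilde\omega)-\Phi(\omega^0,\tilde\omega)|\leq\tfrac12\big(f(\omega^1)-f(\omega^0)\big).
\]
\end{lemma}

\begin{proof}
We use backward induction on the length. For complete histories $\Phi=0$. We run the two games with the same random variables, and abbreviate the superscripts $\omega^0,\omega^1$ to $0,1$.

Suppose that the next step is marked. By (P1), $p_t^0\leq p_t^1$ stochastically, so the extended histories are still ordered. By \eqref{drift}, the mean of $f$ does not change in either game. The induction hypothesis gives the claim.

Suppose that it is not marked. To a choice $q^0$ at $\omega^0$, answer with $q^1=q^0\vee p^1$. This law is admissible at $\omega^1$, and the extended histories are ordered. Note that $c(q)+\frac12\E_q\ell=I(q|p)$. By induction, the cost of $q^1$ plus the expected value of $\Phi$ after the step exceeds the same quantity for $q^0$ by at most
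\[
\tfrac12\big(f(\omega^1)-f(\omega^0)\big)+I(q^1|p^1)-I(q^0|p^0).
\]
The last difference is nonpositive by Lemma \ref{entropy}. This gives one inequality. For the other, answer a choice $q^1$ with $q^0=q^1\wedge p'^0$, and use $c(q)-\frac12\E_q\ell=I(q|p')$.
\end{proof}

Suppose that both histories are equal to $\tilde\omega$ before step $j$, and let the player choose $p_{t_j}^{\tilde\omega}$. By Lemma \ref{onesite}(1) she pays at most $\kappa D_j(\tilde\omega)/2$. After the step the two histories differ at most in their last entry. By Lemma \ref{lip}, replacing hers by the reference changes $\Phi$ by at most $\frac12|\ell^{\tilde\omega}(\omega_j)-\ell^{\tilde\omega}(\tilde\omega_j)|$. By Lemma \ref{onesite}(2), this has mean at most $\kappa D_j(\tilde\omega)/2$. Therefore
\[
\Phi(\tilde\omega,\tilde\omega)\leq\kappa D_j(\tilde\omega)+\E\,\Phi(\tilde\omega\tilde\omega_j,\tilde\omega\tilde\omega_j).
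\]
Iterating and using \eqref{super}, we find
\begin{equation}\label{unmarked}
\Phi(\emptyset,\emptyset)\leq\kappa\sum_j\Delta_{x_j}.
\end{equation}

It remains to bound the cost of the marked steps, which the player did not pay. Put $\lambda=1/(1+\rho)\in(\frac12,1)$. Nelson's hypercontractive inequality \cite{Nelson} states that, for nonnegative functions $h$ and $\tilde h$,
\[
\E\big(h(Z)\tilde h(\tilde Z)\big)^\lambda\leq\big(\E h(Z)\,\E\tilde h(\tilde Z)\big)^\lambda ,
\]
the power on the left being inside the expectation. Apply it at step $i<j$, conditionally on the past and on $t_i$, and use \eqref{super} for both sequences. Whatever the player does, the process
\[
i\longmapsto\big(D_j(\omega_{\leq i})\,D_j(\tilde\omega_{\leq i})\big)^\lambda,\qquad0\leq i<j,
\]
is a supermartingale which starts at $\Delta_{x_j}^{2\lambda}$. A marked step costs at most $KD_j(\omega_{<j})/2$, and $D_j\leq D_j^\lambda$. So the expected cost of step $j$, on the event that it is marked, is at most $Kc_0^{-\lambda}\Delta_{x_j}^{2\lambda}$.

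Take a nearly optimal strategy in \eqref{unmarked}, and add the cost of the marked steps. By \eqref{control},
\[
B_\Sigma(\mu,\mu')\leq\sum_{x\in\Sigma}\big(\kappa\Delta_x+Kc_0^{-\lambda}\Delta_x^{2\lambda}\big).
\]
This is Theorem \ref{holder}, with $\gamma=2\lambda-1$. \qed

\end{document}
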